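# The Weierstrass function has a local time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the occupation measure of $\sum_{k\ge0}\lambda^k\cos 2\pi(b^kx+\theta_k)$ is equivalent to Lebesgue measure on its range, for every real $b>1$, every $\lambda\in(1/b,1)$ and all phases $\theta_k$. Almost every nonempty level set has Hausdorff dimension $1+\log_b\lambda$. For integer $b$ and any periodic Lipschitz $\phi$, the same holds for $\sum\lambda^k\phi(b^kx)$ unless this sum is Lipschitz.

## 1. Introduction

Throughout, $b>1$, $1/b<\lambda<1$, and
$$\alpha=-\log_b\lambda\in(0,1),\qquad \gamma=(\lambda b)^{-1}\in(0,1),\qquad e(x)=e^{2\pi\mathrm ix}.$$
We write $|E|$ for Lebesgue measure. The *occupation measure* of $f$ on an interval $I$ is $\nu_I(E)=|\{x\in I:f(x)\in E\}|$. If it has a density, that density is the *local time* of $f$.

Theorems on prevalent functions, such as Balka's [2], show that graphs are large by adding randomness that spreads out the values of the function. The harder problem is whether explicit functions spread their values in the same way. Geman and Horowitz [8] noted that local times are difficult to obtain for particular nonrandom functions, and asked which Fourier series have one. The Weierstrass function is the basic test case.

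**Known results on graphs.** Mandelbrot conjectured that the Weierstrass graph has Hausdorff dimension $2-\alpha$. Hunt [9] proved this for random phases. Shen [15], following [3], proved it for integer $b$, and Takagi functions are covered by [4]. For $\sum\lambda^k\phi(b^kx)$ with integer $b$, the dichotomy "smooth, or of dimension $2-\alpha$" is due to Ren and Shen [14] for analytic $\phi$, and to Li, Pan, Tong and Xu [12] for $\phi\in C^r$, $r>1$. Liu [13] recently proved it for analytic $\phi$ and all real $b$. As reported there, Iuzhakov proved the formula for cosines with real $b$ and arbitrary phases. Such dimension statements do not imply that a local time exists.

**Known results on local times.** Buczolich, Käenmäki and Maga [6] proved existence for integer $b$ and *prevalent* Lipschitz $\phi$. They deduced that a set of levels of positive measure has level sets of dimension $1-\alpha$. Anttila, Bárány and Käenmäki [1, Conjecture 1.7] conjectured that, for prevalent $\phi$, this holds for almost every level in the range. Square-integrable local times for certain Takagi-type functions are obtained in [10].

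Call $h:\mathbb R\to\mathbb R$ a *drift* if $|h(x)-h(x')|\le K|x-x'|^{\alpha'}$ whenever $|x-x'|\le1$, for some $K\ge1$ and $\alpha'\in(\alpha,1]$.

**Theorem 1.** *Let $f=W+h$, where $h$ is a drift and $W$ is of one of the following types.*

* **Type I:** *$b>1$ is real and $W(x)=\sum_{k\ge0}\lambda^k\operatorname{Re}\big(c_ke(b^kx)\big)$, with $c_k\in\mathbb C$ and $1/K\le|c_k|\le K$.*
* **Type II:** *$b$ is an integer, $\phi$ is Lipschitz and $1$-periodic, and $W(x)=\sum_{k\ge0}\lambda^k\phi(b^kx)$ is not Lipschitz.*

*Then the following hold on every compact interval $I$ of positive length.*

1. *$\nu_I$ is equivalent to Lebesgue measure on $f(I)$. For every $A>0$, its density $\mathcal L$ satisfies*
$$\int\mathcal L\log^A(2+\mathcal L)<\infty,\qquad \|\mathcal L(\cdot+t)-\mathcal L\|_1=O\big((\log 1/t)^{-A}\big)\quad(t\downarrow0).$$
2. *For Lebesgue almost every $y\in f(I)$, the set $I\cap f^{-1}(y)$ has Hausdorff and box dimension $1-\alpha$.*
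3. *Over any Borel subset of $I$ of positive measure, the graph of $f$ has Hausdorff dimension $2-\alpha$. It has positive Hausdorff measure for each gauge $r^{2-\alpha}\exp((\log 1/r)^\epsilon)$, $0<\epsilon<1$.*

To my knowledge, (1) and (2) are new already for the classical cosine series with integer $b$. For type II, even the dimension formula is new at Lipschitz regularity.

Part (2) proves the conjecture of [1] quoted above and identifies the exceptional $\phi$. Indeed, if $W$ is Lipschitz, then $\phi=W-\lambda W(b\,\cdot)$ gives $\operatorname{Lip}\phi\ge(\lambda b-1)\operatorname{Lip}W$. Such $\phi$ therefore form a closed proper subspace, which is shy.

The restriction $\alpha'>\alpha$ is necessary, as $h=-W$ shows. So is $\lambda b>1$: the classical Takagi function, with $\lambda b=1$, has singular occupation measure [5]. We do not prove that $\mathcal L\in L^2$, and for noninteger $b$ we treat only type I.

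**Method.** We observe $f(X)$ with a small additive noise and reveal the binary digits of $X$ one at a time. A bounded martingale measures the oscillation of the occupation measure at the scale of the noise. Since $\alpha<1$, many digits remain undetermined by the observation. At such a digit, a suitable almost period of $f$ shifts the competing branches against each other by about the noise scale. This forces the martingale to move by an amount comparable to its size, so it must have started very close to zero.

Comparing nearby projections at the scale where they decouple is an idea used by Wu [16]. The repeated gain is in the spirit of Dolgopyat's method [7]. In Section 5 we resample low frequencies, translate along Galois conjugates $z$, and pass from $\lambda$ to $\lambda|z|$; these devices also occur in [13]. An $L^1$ smoothing approach to projections of self-similar measures appears in [11]. No result of these papers is used below.

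## 2. Reduction to a smoothing estimate

Let $\hat g(\xi)=\int g(y)e(-\xi y)\,dy$. Fix a real even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-\frac14,\frac14]$ and $\hat\varphi=0$ outside $[-\frac12,\frac12]$. Put
$$\kappa(y)=\varphi(y)-2^{-\alpha}\varphi(2^{-\alpha}y),\qquad \kappa^{(N)}(y)=2^{\alpha N}\kappa(2^{\alpha N}y).$$
Then $\hat\kappa$ is supported in $\{\frac18\le|\xi|\le\frac12\}$.

**Theorem 2.** *For $f$ as in Theorem 1 and all $A,N\ge1$,*
$$\|\kappa^{(N)}*\nu_I\|_1\le CN^{-A}.\tag{1}$$
*The constant depends only on $A,|I|,b,\lambda,K,\alpha'$, and on $\phi$ for type II.*

We first record what (1) implies by itself. The sum $\varphi+\kappa^{(1)}+\dots+\kappa^{(N)}$ equals $2^{\alpha N}\varphi(2^{\alpha N}\cdot)$, so $\nu_I$ has a density $\mathcal L$. For each $N$ we can write $\mathcal L=g_1+g_2$ with
$$\|g_1\|_\infty+\|g_1'\|_1\le C2^{\alpha N},\qquad \|g_2\|_1\le C_AN^{-A}.$$
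Choosing $2^{\alpha N}\asymp t^{-1/2}$ gives the modulus of continuity in Theorem 1. Choosing $2^{\alpha N}\asymp|E|^{-1/2}$ gives
$$\nu_I(E)\le C_A(\log 1/|E|)^{-A}\qquad(|E|\le\tfrac12).\tag{2}$$
Together with the Hardy–Littlewood weak type inequality, this yields
$$\nu_I\Big\{y:\sup_{r>0}r^{-1}\nu_I([y-r,y+r])>M\Big\}\le C_A(\log M)^{-A}\qquad(M\ge2).\tag{3}$$
In particular, $\int\mathcal L\log^A(2+\mathcal L)<\infty$ for all $A$.

**Proof of Theorem 1 from Theorem 2.** The rescalings $\lambda^{-k}f(b^{-k}\cdot)$, $k\ge0$, are of the same type as $f$, with uniform constants. Indeed, the first $k$ terms of the series become a drift with Lipschitz constant $O(\sum_{i\ge1}\gamma^i)$. So (2) and (3) hold uniformly for these rescalings.

Let $y=f(x)$, and let $J\subset I$ be an interval of length $b^{-k}$ containing $x$. The measure $\nu_J$ is carried by $\{\mathcal L>0\}\cap[y-C\lambda^k,y+C\lambda^k]$. By the rescaled (2), this set has measure at least $c\lambda^k$. Thus no point of $f(I)$ is a density point of $\{\mathcal L=0\}$, which completes part (1).

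Next apply the rescaled (3) on intervals of length $3$, with $M=\exp(k^\epsilon)$ and $A=2/\epsilon$. By Borel–Cantelli, for almost every $x\in I$, all large $k$ and all $r>0$,
$$|\{x':|x'-x|\le b^{-k},\ |f(x')-f(x)|\le r\}|\le r\,b^{-k(1-\alpha)}e^{k^\epsilon}.\tag{4}$$
Take $r=b^{-k}$. Since $\epsilon$ is arbitrary, the mass distribution principle gives the lower bounds in part (3). The upper bound holds because $f$ is $\alpha$-Hölder.

Let $m_y$ be the conditional probability measures of Lebesgue measure on $I$ given $f=y$. For $\nu_I$-almost every $y$ and every rational interval $J$,
$$m_y(J)=\lim_{r\to0}\frac{|\{x\in J\cap I:|f(x)-y|\le r\}|}{2r\mathcal L(y)}.$$
By (4), for almost every $y\in f(I)$ the lower local dimension of $m_y$ is at least $1-\alpha$ at $m_y$-almost every point.

Conversely, let $n_k(y)$ count the dyadic intervals of length $2^{-k}$ meeting $I\cap f^{-1}(y)$. Hölder continuity gives $\int n_k\le C2^{k(1-\alpha)}$. Hence, for almost every $y$, we have $n_k(y)\le k^22^{k(1-\alpha)}$ for all large $k$. This proves part (2). ∎

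## 3. A criterion for smoothing

In this section $f:\mathbb R\to\mathbb R$ is any function with $|f(x)-f(x')|\le C|x-x'|^\alpha$ for $|x-x'|\le1$. For a large integer $N$ put
$$w=\lfloor N^{1/20}\rfloor,\qquad D=\lceil 2/(1-\alpha)\rceil,\qquad F=2^{\alpha N}f,\qquad \Psi_\tau(x)=F(x+\tau)-F(x).$$
A quantity is *negligible* if it is $O(N^{-A})$ for every $A$. We use integer levels $j$ with
$$w^{11/4}\le N-j\le w^3,\tag{5}$$
and all estimates are uniform in $j$.

Suppose we are given parameters $s,L,\eta$ and, for the level $j$, a random real number $\tau$.

* Points $x,x'$ are *separated* if $\mathbb P\big(\eta\le|\Psi_\tau(x)-\Psi_\tau(x')|\le1\big)\ge1/w$.
* $U_j(x)$ is the set of $x'$ with $|x'-x|\le2^{-j}$ that are not separated from $x$.
* The point $x$ is *$j$-bad* if $U_j(x)$ cannot be covered by $2^{sL}$ intervals of length $2^{-j-L}$.

**Hypothesis (H).** There is $s\in(0,1-\alpha)$ with the following property. For every $\varepsilon>0$ and every sufficiently large integer $L$, there is $\eta\in(0,1)$ such that, for all large $N$ and each $j$ in (5), some random $\tau$ satisfies:

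* **(H1)** $|\tau|\le2^{-N/2}$, and $\mathbb E\sup_{|x-x'|\le2^{-j-w}}|\Psi_\tau(x)-\Psi_\tau(x')|$ is negligible.
* **(H2)** The open $2^{-j-L}$-neighbourhood of the $j$-bad points fills at most a proportion $\varepsilon$ of every interval of length $2^{-N+D(N-j)}$.

**Proposition 3.** *Hypothesis (H) implies (1). The constant depends only on $A$, $|I|$, $\alpha$, the Hölder constant, and the constants in (H).*

### 3.1. The basic inequality

Let $p(y)=1/(\pi(1+y^2))$. For a bounded interval $J$ put
$$p_J(y)=\frac1{|J|}\int_Jp(y-F(x))\,dx,\qquad \kappa_J(y)=\frac1{|J|}\int_J\kappa(y-F(x))\,dx,\qquad \chi_J=\frac{\kappa_J}{p_J}.$$
We have $|\kappa|+|\kappa'|+|p'|\le Cp$, so $|\chi_J|\le C$. Each function $g\in\{p,\ p_J,\ 1/p_J\}$ satisfies
$$g(y+t)\le2(1+t^2)g(y).\tag{6}$$

The first lemma says that $\chi_J$ has no short approximate period.

**Lemma 4.** *Let $\omega>0$ be integrable, with $\omega(y+u)\le8(1+u^2)^3\omega(y)$ for all $y,u$. If $\eta\le|t|\le1$, then*
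$$\|\chi_J\|_{L^2(\omega)}\le C_\eta\|\chi_J(\cdot+t)-\chi_J\|_{L^2(\omega)}.$$

*Proof.* Fix a Schwartz function $\varphi_1\ge0$ with $\varphi_1(0)=1$ and $\hat\varphi_1$ supported in $[-\frac1{16},\frac1{16}]$. The Fourier transform of $u\mapsto\varphi_1(u)\kappa_J(y+u)$ vanishes on $t^{-1}\mathbb Z$. By Poisson summation,
$$\sum_{n\in\mathbb Z}\varphi_1(nt)\,p_J(y+nt)\,\chi_J(y+nt)=0.$$
The weights $\varphi_1(nt)p_J(y+nt)$ are nonnegative and have sum at least $p_J(y)$. Hence, by (6),
$$|\chi_J(y)|\le\sum_n2(1+n^2)\varphi_1(nt)\,|\chi_J(y+nt)-\chi_J(y)|.$$
Telescoping and the hypothesis on $\omega$ give
$$\|\chi_J(\cdot+nt)-\chi_J\|_{L^2(\omega)}\le C(1+|n|)^4\|\chi_J(\cdot+t)-\chi_J\|_{L^2(\omega)}.$$
The resulting series converges uniformly for $|t|\ge\eta$. ∎

**Lemma 5.** *Let $X$ be uniform on $J$, let $Z$ be independent of $X$ with density $p$, and let $Y=F(X)+Z$. Let $X'$ be a conditionally independent copy of $X$ given $Y$. For any Borel function $\Psi$ and any bounded Borel function $g$,*
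$$\mathbb E\big[\chi_J(Y)^2;\ \eta\le|\Psi(X)-\Psi(X')|\le1\big]\le C_\eta\,\mathbb E\big|\chi_J(Y)-g(Y+\Psi(X))\big|^2.$$

*Proof.* The density of $(X,X',Y)$ is $|J|^{-2}\omega_{x,x'}(y)$, where
$$\omega_{x,x'}(y)=p(y-F(x))\,p(y-F(x'))/p_J(y).$$
By (6), Lemma 4 applies to this weight. Put $d(x,y)=\chi_J(y)-g(y+\Psi(x))$ and $t=\Psi(x)-\Psi(x')$. Then
$$\chi_J(y+t)-\chi_J(y)=d(x',y+t)-d(x,y).$$
If $\eta\le|t|\le1$, it follows that
$$\int\chi_J^2\,\omega_{x,x'}\,dy\le C_\eta\int\big(d(x,y)^2+d(x',y)^2\big)\omega_{x,x'}(y)\,dy.$$
Now integrate over these pairs $(x,x')$. ∎

### 3.2. Proof of Proposition 3

Fix an integer $A\ge1$, and set
$$\sigma=(1-\alpha-s)/10,\qquad q=\lceil D/\sigma\rceil,\qquad \varepsilon=\tfrac13\sigma q^{-8A^2}.$$
Take $L\ge2/\sigma$ and $\eta$ from (H), and put $\mu=2^{-L-6/\sigma}$. Constants may depend on all these choices.

**Step 1: a martingale.** Let $T$ be uniform on $I$. Given $T$, let $X$ be uniform on $[T,T+2^{-\lceil N/2\rceil})$. Bisect this interval repeatedly, and let $I_j$ be the half-open piece of length $2^{-j}$ containing $X$. Let $Z$ be independent with density $p$, and put
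$$Y=F(X)+Z,\qquad \mathcal F_j=\sigma(T,I_j,Y),\qquad M_j=\chi_{I_j}(Y),\qquad Q_j=\mathbb EM_j^2.$$
By Bayes' formula, $M_j=\mathbb E[\kappa(Z)/p(Z)\mid\mathcal F_j]$. So $(M_j)$ is a bounded martingale.

Let $G_j\in\mathcal F_j$ be the event that two independent samples from the conditional law of $X$ given $\mathcal F_j$ are separated at level $j$ with probability at least $\mu^2$. We claim that
$$\mathbb E[M_j^2;G_j]\le Cw\,(Q_{j+w}-Q_j)+\text{negligible}.\tag{7}$$

Fix a value of $\tau$, and put $M_i^\tau=\chi_{I_i+\tau}(Y+\Psi_\tau(X))$. This is what $M_i$ becomes when $T$ is replaced by $T+\tau$. That replacement changes the law of $T$ by $O(|\tau|)$ in total variation, so
$$\mathbb E(M^\tau_{j+w}-M^\tau_j)^2\le Q_{j+w}-Q_j+C|\tau|.$$
The quotient $M^\tau_{j+w}$ is obtained from $M_{j+w}$ by shifting the arguments of $\kappa$ and $p$ by $\Psi_\tau(X)-\Psi_\tau(x)$, where $x\in I_{j+w}$ is the variable of integration. Since $|\kappa'|+|p'|\le Cp$,
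$$|M^\tau_{j+w}-M_{j+w}|\le C\min\big(1,\operatorname{osc}_{I_{j+w}}\Psi_\tau\big).$$
Average over $\tau$, taken independent of everything else. By (H1),
$$\mathbb E(M_j-M_j^\tau)^2\le6(Q_{j+w}-Q_j)+\text{negligible}.$$
Now apply Lemma 5 conditionally on $T,I_j,\tau$, with $g=\chi_{I_j+\tau}$. It bounds the left side below by $C_\eta^{-1}w^{-1}\mu^2\,\mathbb E[M_j^2;G_j]$. This proves (7).

**Step 2: many of the events $G_j$ occur.** Let $m$ be an integer with $w^{11/4}\le2\sigma m$ and $m\le w^3$. Put
$$r=\lfloor(1-2\sigma)m/L\rfloor,\qquad j_i=N-m+iL\quad(0\le i\le r).$$
View $I_{j_0}\supset\dots\supset I_{j_r}$ as a path in a tree in which each interval has $2^L$ children. Given $Y$, a child $J'$ of $J$ has conditional probability $2^{-L}p_{J'}(Y)/p_J(Y)$. Call $J'$ *heavy* if this probability is at least $\mu$. Call $J$ *thin* if it has at most $2^{sL+1}$ heavy children. A step is *ordinary* if it goes from a thin interval to a heavy child.

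We first show that many steps are not ordinary. Since $F(I_{j_0})$ has diameter $O(2^{\alpha m})$,
$$\mathbb P\big(p_{I_{j_0}}(Y)<2^{-(\alpha+\sigma)m}\big)\le\mathbb P(|Z|>2^{\alpha m})+C2^{-\sigma m},$$
which is negligible. Outside this event, each path has probability at most $2^{-rL+(\alpha+\sigma)m}$ given $\mathcal F_{j_0}$. The number of paths with at most $\sigma r$ non-ordinary steps is at most
$$2^r\,2^{\sigma rL}\,2^{(sL+1)r}\le2^{(s+2\sigma)rL}.$$
Since $1-s-2\sigma=\alpha+8\sigma$ and $rL\ge(1-3\sigma)m$, these paths have total probability at most $2^{-4\sigma m}$.

At each step, the conditional probability of entering a child that is not heavy is at most $2^L\mu$. So the probability of doing this at least $\sigma r/3$ times is at most $2^r(2^L\mu)^{\sigma r/3}=2^{-r}$.

Suppose that $I_{j_i}$ is not thin, and that $I_{j_{i+1}}$ is heavy and contains no $j_i$-bad point. For each $x\in I_{j_{i+1}}$, the set $U_{j_i}(x)$ meets at most $2^{sL+1}$ children, so it misses some heavy child. Therefore $G_{j_i}$ occurs.

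Let $\mathcal E_m$ be the event that $I_{j_{i+1}}$ contains a $j_i$-bad point for at least $\sigma r/3$ indices $i<r$. We have shown:

> Outside $\mathcal E_m$ and an event of negligible probability, at least $\sigma r/3$ of the events $G_{j_i}$ occur.

By (H2) and Markov's inequality,
$$\mathbb P(\mathcal E_m\mid T,I_{N-Dm})\le3\varepsilon/\sigma=q^{-8A^2}.\tag{8}$$
Moreover, $\mathcal E_m$ is determined by $T$ and $I_{j_r}$, and $j_r\le N-Dm/q$. Thus the bounds (8) multiply as $m$ runs through powers of $q$.

**Step 3: iteration.** Put $N_a=N-\lfloor w^{3-a/(8A)}\rfloor$ for $0\le a\le2A$, and fix $a<2A$. Consider the powers $m$ of $q$ with
$$\sigma^{-1}(N-N_{a+1})\le m\le N-N_a.$$
There are at least $(8A)^{-1}\log_qw-C$ of them. By (8), the probability that $\mathcal E_m$ occurs for all of them is $O(w^{-A})$. Hence, with probability $1-O(w^{-A})$, at least $cw^{11/4}$ of the events $G_j$ with $N_a\le j\le N_{a+1}-w$ occur.

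Let $\rho_l$ be the $l$-th level in this range at which $G_j$ occurs, or $N_{a+1}$ if there is no such level. This is a stopping time. For $1\le l\le cw^{11/4}$, optional stopping gives
$$Q_{N_a}\le\mathbb EM_{\rho_l}^2\le\mathbb E[M_{\rho_l}^2;\rho_l<N_{a+1}]+Cw^{-A}.$$
Average over $l$ and apply (7). The sum of $Q_{j+w}-Q_j$ over our range is at most $wQ_{N_{a+1}}$, so
$$Q_{N_a}\le Cw^{-11/4}\sum_j\mathbb E[M_j^2;G_j]+Cw^{-A}\le Cw^{-3/4}Q_{N_{a+1}}+Cw^{-A}.$$
Iterating $2A$ times gives $Q_{N_0}\le Cw^{-A}$.

Finally, the law of $X$ is within $O(2^{-N/2})$ of the uniform law on $I$ in total variation. Therefore
$$|I|^{-1}\|\kappa^{(N)}*\nu_I\|_1\le\mathbb E\|\kappa_{I_{N_0}}\|_1+C2^{-N/2}=\mathbb E|M_{N_0}|+C2^{-N/2}\le Cw^{-A/2}.$$
Since $A$ was arbitrary, (1) follows. ∎

### 3.3. Notation for verifying (H)

It remains to verify (H) for both types, with uniform constants. Fix a large $N$ and a level $j$ in (5). We consider only pairs with $|x-x'|\le2^{-j}$, and call such a pair *distant* if $|x-x'|\ge2^{-j-L}$.

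The drift contributes at most $2K2^{\alpha N-\alpha'j}$ to $\Psi_\tau(x)-\Psi_\tau(x')$, which is negligible.

For a small constant $\delta_0>0$, a *source index* is an integer $k$ with
$$c\delta_0\le2^{\alpha N-j}(\lambda b)^k\le\delta_0,$$
where $c>0$ is a suitable fixed constant. Then $b^{-k}\asymp2^{-N+(N-j)/(1-\alpha)}$. Hence both ratios
$$2^{-j}/b^{-k}\qquad\text{and}\qquad b^{-k}/2^{-N+D(N-j)}\tag{9}$$
are negligible. Write
$$\Delta=2^{\alpha N}(\lambda b)^k|x-x'|.$$
We always have $\Delta\le\delta_02^j|x-x'|$. For distant pairs, $\Delta\ge c\delta_02^{-L}$.

## 4. Type II

Fix a bounded periodic Borel version of $\phi'$, and define
$$S(y)=\sum_{i\ge1}\gamma^i\phi'(b^{-i}y),\qquad \Omega(y)=\sup_{a\in\mathbb Z}S(y+a)-\inf_{a\in\mathbb Z}S(y+a).$$
The identity $S(by)=\gamma(\phi'(y)+S(y))$ gives $\Omega(by)\ge\gamma\Omega(y)$. By ergodicity of $y\mapsto by$ on $\mathbb R/\mathbb Z$, the periodic set $\{\Omega>0\}$ is null or conull.

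Suppose it is null. Then $S$ is $1$-periodic almost everywhere, and the same identity shows that $S$ has mean zero. Its periodic Lipschitz primitive $V$ satisfies $\phi=\lambda V(b\,\cdot)-V+\text{const}$. Then $W=-V+\text{const}$ is Lipschitz, contrary to assumption. Hence $\Omega>0$ almost everywhere.

Given $\varepsilon$, choose $\eta_0>0$ such that $\Omega\ge8\eta_0$ outside a periodic set of density at most $\varepsilon/3$. Choose $d$ with $\sup|\phi'|\sum_{i>d}\gamma^i\le\eta_0/2$. Let $S_d$ be the sum of the first $d$ terms of $S$; it has period $b^d$. By Lebesgue's differentiation theorem and Egorov's theorem, there is a $b^d$-periodic set $E$ of density at least $1-2\varepsilon/3$ with two properties:

* For each $y\in E$, some integer $0\le a<b^d$ satisfies $|S_d(y+a)-S_d(y)|\ge3\eta_0$.
* The points $y+a$, with $y\in E$ and $a\in\mathbb Z$, are Lebesgue points of $S_d$, uniformly.

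Let $k$ be a source index, and let $\tau=ab^{-k}$ with $a$ uniform in $\{0,\dots,b^d-1\}$. This translation fixes all terms of $W$ of index at least $k$. So, almost everywhere,
$$\frac d{dx}\big(W(x+\tau)-W(x)\big)=(\lambda b)^k\big(S_d(b^kx+a)-S_d(b^kx)+\text{error}\big),\qquad|\text{error}|\le\eta_0.$$
Thus $|\Psi_\tau(x)-\Psi_\tau(x')|\le C\Delta+\text{negligible}$, which gives (H1). Choose $\delta_0$ with $C\delta_0\le\frac12$.

Suppose that $b^kx_0\in E$, that $|x-x_0|<2^{-j-L}$, and that $x,x'$ are distant. Take the integer $a$ associated with $b^kx_0$, and integrate the derivative between $x$ and $x'$. By (9) and the uniform Lebesgue point property, for large $N$,
$$|\Psi_\tau(x)-\Psi_\tau(x')|\ge\eta_0\Delta-\text{negligible}.$$
This value of $a$ has probability $b^{-d}\ge1/w$. So, for small $\eta$, the pair is separated, and $U_j(x)$ is covered by two intervals of length $2^{-j-L}$. By (9) and the density of $E$, (H2) holds with $s=(1-\alpha)/2$. This proves Theorem 2 for type II. ∎

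## 5. Type I

### 5.1. Almost periods

Given $P(z)=\sum_lP_lz^l\in\mathbb Z[z]$, call a real sequence $(v_i)_{i\in\mathbb Z}$ *admissible* if $\sum_lP_lv_{i+l}\in\mathbb Z$ for all $i$. The following quantitative Kronecker lemma needs no Diophantine assumption on $b$.

**Lemma 6.** *For every large $n$ there is a nonconstant irreducible $P\in\mathbb Z[z]$, with $P_0\ne0$, such that:*

1. *If $b$ is algebraic, then $P$ is its minimal polynomial. Otherwise, $P=z-2$ or $|P(b)|\le e^{-n^3/2}$.*
2. *For each admissible $v$ there is a rational $t$ with $|t|<e^{2n^4}$ and $\operatorname{dist}(b^it-v_i,\mathbb Z)<b^{-n}$ for $0\le i\le2n$.*

*Proof.* Put $H=\lceil b^{3n}\rceil$. Let $\mathcal R$ be the set of nonzero integer polynomials $R$ of degree at most $2n$, with coefficients bounded by $H$, such that $|R(b)|\le e^{-n^4}$. If $\mathcal R$ is empty, take $P=z-2$.

Otherwise, a member of $\mathcal R$ has a nonconstant irreducible factor $P$ with $|P(b)|\le e^{-n^3/2}$. In particular $P\ne\pm z$. By multiplicativity of the Mahler measure, the coefficients of $P$ are bounded by $e^{O(n)}$.

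Suppose some $R\in\mathcal R$ were coprime to $P$. Their resultant would be a nonzero integer of the form $U(b)P(b)+V(b)R(b)$, where $U,V$ have degree less than $2n$. The coefficients of $U,V$ are minors of the Sylvester matrix, so they are bounded by $e^{O(n^2)}$. This is impossible for large $n$. Hence $P$ divides every member of $\mathcal R$ in $\mathbb Z[z]$. If $b$ is algebraic, its minimal polynomial belongs to $\mathcal R$, so (1) follows.

For admissible $v$ we now have $\sum_iR_iv_i\in\mathbb Z$ for all $R\in\mathcal R$. Let $t$ have the Fejér distribution with $\mathbb Ee(\xi t)=(1-e^{n^4}|\xi|)_+$. Then $\mathbb P(|t|\ge e^{2n^4})\le e^{-n^4}$.

The function $\Phi(\theta)=\prod_{i=0}^{2n}\cos^{2H}(\pi\theta_i)$ has nonnegative Fourier coefficients, and its constant term is at least $(2H+1)^{-2n-1}$. In the Fourier expansion of $\mathbb E\Phi((b^it-v_i)_i)$, only the zero frequency and the members of $\mathcal R$ contribute, and all contributions are nonnegative. So this expectation is at least $e^{-O(n^2)}$.

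However, $\Phi(\theta)\le\exp(-b^n)$ if some $\operatorname{dist}(\theta_i,\mathbb Z)\ge b^{-n}$. Hence some $t$ satisfies the inequalities in (2). They are strict, so $t$ can be taken rational. ∎

Take $n=w^4$, and define $k_j$ by $b^{k_j}\le2^j<b^{k_j+1}$. Given an admissible $v$, apply the lemma to $(v_{k_j-n+i})_i$. Take the first suitable $t$ in a fixed enumeration of $\mathbb Q$, and put $\tau=b^{n-k_j}t$. Since $n^4\le N^{4/5}$, we have $|\tau|\le2^{-N/2}$.

For $|x-x'|\le2^{-j}$ put
$$B_i=2^{\alpha N}\lambda^ic_i\big(e(b^ix)-e(b^ix')\big),$$
with $c_i=0$ for $i<0$. If $k$ is a source index, then for all $i\in\mathbb Z$,
$$|B_{k_j+i}|\le C2^{\alpha(N-j)}\min(\gamma^{-i},\lambda^i),\qquad |B_{k+i}|\le2\pi K\Delta\gamma^{-i}.\tag{10}$$
Because $N-j\le w^3=o(n)$, the terms with $|i-k_j|>n$ and the approximation errors of Lemma 6 are negligible. Thus, uniformly in $v,x,x'$,
$$\Psi_\tau(x)-\Psi_\tau(x')=\Sigma+\text{negligible},\qquad \Sigma:=\sum_i\operatorname{Re}\big[B_i(e(v_i)-1)\big].\tag{11}$$

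It remains to choose a random admissible sequence. Put $\gamma_*=\gamma\exp(w^{-5/2})$. There are four cases. In the first three we take $s=(1-\alpha)/2$ and any $L$ with $2^{sL}\ge4$, and every sufficiently small $\eta$ works. It is therefore harmless that, for transcendental $b$, the case may depend on $N$.

### 5.2. Case 1: $|P_0|\ge2$

Let $k$ be a source index, and set $v_i=0$ for $i>k$. Successively for $i=k,k-1,\dots$, choose $v_i\in[0,1)$ uniformly among the $|P_0|$ solutions of
$$P_0v_i\equiv-\sum_{l\ge1}P_lv_{i+l}\pmod1.$$
By (10), $|\Sigma|\le C\Delta$, which gives (H1). Take $\delta_0$ with $C\delta_0\le\frac12$.

The variables $e(v_k),e(v_{k-1}),\dots$ are martingale differences, and $e(v_k)$ is a uniformly distributed $|P_0|$-th root of unity. Therefore $\mathbb E\Sigma^2\ge\frac12(\operatorname{Re}B_k)^2$. By (9),
$$|\operatorname{Re}B_k|=\Delta\big(2\pi|\operatorname{Im}(c_ke(b^kx))|+o(1)\big).$$
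Suppose that $|\operatorname{Im}(c_ke(b^kx))|\ge\eta_0$. Then $|\Sigma|\ge\eta_0\Delta/2$ with probability bounded below. For small $\eta$, the point $x$ is therefore separated from every distant $x'$.

The remaining $x$ form a $b^{-k}$-periodic set consisting of two intervals per period, each of relative length $O(\eta_0)$. For small $\eta_0$, (H2) follows from (9).

### 5.3. Case 2: $P$ has a root $z$ with $|z|\le\gamma_*$

For large $N$ we have $0<|z|\le\gamma^{2/3}$. Let $k$ be a source index, and put $v_{k+i}=\operatorname{Re}(\zeta z^i)$. Here $\zeta=\varrho\Gamma$, where $\Gamma$ has independent standard normal real and imaginary parts. The factor $\varrho$ is independent of $\Gamma$ and uniform in
$$\{R\}\cup\{2^{-l}:l\in\mathbb Z,\ 0\le l\le w^{2/3}\},$$
for a large constant $R$ chosen below.

We have
$$\sum_i|B_{k+i}|\min(1,|z|^i)\le\Delta e^{C\sqrt w}+\text{negligible}.\tag{12}$$
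To see this, use the second bound of (10) for $i\le C_0w^3$ and the first for the remaining terms, with $C_0$ large. Since $\mathbb E|\zeta|$ is bounded, (12) gives (H1).

Let $x,x'$ be distant, and put $a_i=B_{k+i}/\Delta$. Then $|a_i|\le2\pi K\gamma^{-i}$ and $|a_0|\ge1/K$. Write $\Sigma/\Delta=\ell(\zeta)+\rho(\zeta)$, where
$$\ell(\zeta)=\sum_{i>0}\operatorname{Re}(2\pi\mathrm ia_i)\operatorname{Re}(\zeta z^i)$$
is real linear. By (12), $\|\ell\|\le e^{C\sqrt w}$. Since $|z|^2/\gamma\le\gamma^{1/3}$, Taylor's formula gives $|\rho(\zeta)|\le C_1(1+|\zeta|^2)$, with $C_1=C_1(K,\gamma)$.

*Suppose $\|\ell\|\ge20C_1$.* Some allowed $\varrho\le1$ has $\varrho\|\ell\|\in[10C_1,20C_1]$. With probability bounded below, $|\Gamma|\le1$ and $|\ell(\Gamma)|\ge\|\ell\|/2$. For this $\varrho$ we then have $3C_1\le|\Sigma/\Delta|\le22C_1$.

*Suppose $\|\ell\|<20C_1$.* Condition on $\varrho=R$, and put
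$$g(\xi)=\mathbb Ee(\operatorname{Re}(\zeta\xi))=\exp(-2\pi^2R^2|\xi|^2)\qquad(\xi\in\mathbb C).$$
Let $\epsilon_R$ be the supremum of $g$ and its first two derivatives on $\{|\xi|\ge1-\gamma^{2/3}\}$. Then $\epsilon_R\to0$ as $R\to\infty$. In $\mathbb E[(\Sigma/\Delta)e(-\operatorname{Re}\zeta)]$, the term of index $i$ contributes
$$\tfrac12a_i\big(g(z^i-1)-g(-1)\big)+\tfrac12\bar a_i\big(g(-z^i-1)-g(-1)\big).$$
For $i=0$ this is $a_0/2+O(\epsilon_R)$. The terms with $i<0$ sum to $O(\epsilon_R)$. For $i>0$, expand $g$ at $-1$. The linear terms sum to $O(\|\ell\|\epsilon_R)$, and the remainders to $O(\epsilon_R\sum_{i>0}\gamma^{-i}|z|^{2i})$.

So for a suitable $R=R(K,\gamma)$ we have $\mathbb E|\Sigma/\Delta|\ge1/(4K)$, while $\mathbb E|\Sigma/\Delta|^2\le C(K,\gamma)$.

In both situations, $c_2\le|\Sigma/\Delta|\le C_2$ with unconditional probability at least $cw^{-2/3}$, where the constants depend only on $K$ and $\gamma$. Take $\delta_0\le1/(2C_2)$ and then $\eta$ small. All distant pairs are then separated, so there are no bad points.

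This case uses the lower bound on the coefficients only at the source index.

### 5.4. Linearization for the remaining cases

Let $u$ be a real sequence with $\sum_lP_lu_{i+l}=0$ for all $i$, and suppose that
$$|u_i|\le C(1+|i|)^C\gamma_*^{\,i}\quad(i\le0),\qquad |u_i|\le C(1+i)^C\lambda^{-i/2}\quad(i\ge0).\tag{13}$$
For an integer $l\ge0$, put $v_{k_j+i}=2^{-l-\alpha N}\lambda^{-k_j}u_i$. Define
$$\psi_u(x)=\sum_i\lambda^iu_i\operatorname{Re}\big[2\pi\mathrm i\,c_{k_j+i}\,e(b^{k_j+i}x)\big].$$

By (10) and (13), the product $|B_{k_j+i}v_{k_j+i}|$ is at most $C(1+|i|)^C\exp(-|i|w^{-5/2})$ for $i<0$, and at most $C(1+i)^C\lambda^{i/2}$ for $i\ge0$. These bounds have sum at most $w^C$, and the part with $|i|>w^{8/3}$ is negligible. For $|i|\le w^{8/3}$, the number $v_{k_j+i}$ is itself negligible, because $N-j\ge w^{11/4}$. We can therefore linearize (11):
$$\Psi_\tau(x)-\Psi_\tau(x')=2^{-l}\big(\psi_u(x)-\psi_u(x')\big)+\text{negligible}.$$
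Summing the series for $\psi_u$ with (13) also gives
$$|\psi_u(x)-\psi_u(x')|\le w^C(2^j|x-x'|)^{\alpha/3}.$$

Now choose $u$ uniformly from a list of bounded length, and choose $l$ uniformly among the integers in $[0,\sqrt w]$. The last two displays give (H1).

Let $\eta\le\frac18$. If $|\psi_u(x)-\psi_u(x')|\ge2\eta$, then some allowed factor $2^{-l}$ brings this difference into $[2\eta,\frac12]$, so the pair is separated. Hence
$$U_j(x)\subset\{x':|\psi_u(x')-\psi_u(x)|<2\eta\text{ for every }u\text{ in the list}\}.\tag{14}$$

### 5.5. Case 3: $b$ is transcendental, and Cases 1 and 2 do not apply

Here $|P_0|=1$, all roots of $P$ have modulus greater than $\gamma_*$, and $|P(b)|\le e^{-n^3/2}$. Put $d=\lceil30/\alpha\rceil$.

For large $N$, at least $d$ roots have modulus at most $\lambda^{-1/2}$. Otherwise, the leading coefficient times the product of the remaining roots would have modulus at most $\gamma^{-d}$. This bounds the degree, the leading coefficient and all the roots. Only finitely many $P$ are then possible, contradicting $0<|P(b)|\le e^{-n^3/2}$.

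Choose $d$ or $d+1$ of these roots, forming a set closed under conjugation. They define a real monic factor of $P$. Fix consecutive negative integers $i_1,\dots,i_d$, depending only on $b$ and $d$, with $b^{i_a}\le1/100$. The recurrence defined by this factor has real solutions $u^{(1)},\dots,u^{(d)}$ with
$$u^{(a)}_{i_{a'}}=\mathbf 1_{\{a=a'\}}.$$
Its companion matrix and the inverse have bounded norms, and the eigenvalues have moduli in $[\gamma_*,\lambda^{-1/2}]$. Unitary triangularization therefore gives (13) with uniform constants. We use this list in §5.4.

Let $\mathcal T$ be the set of triples in $[-3,3]^3$ whose mutual distances are at least $2^{-L}/b$. For $\mathbf t\in\mathcal T$, let $E_i(\mathbf t)$ be the second divided difference of $t\mapsto e(b^it)$ at $\mathbf t$. A second divided difference is half an average of the second derivative. Together with the spacing of the triple, this gives
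$$|E_i|\le C_L\min(1,b^{2i}),\qquad |E_{i_a}|\ge c.$$
For $\theta\in(\mathbb R/\mathbb Z)^{\mathbb Z}$ define
$$\Theta_a(\theta,\mathbf t)=\sum_i\lambda^iu_i^{(a)}\operatorname{Re}\big[2\pi\mathrm i\,c_{k_j+i}\,e(\theta_i)E_i(\mathbf t)\big],\qquad \Xi(\theta)=\min_{\mathbf t\in\mathcal T}\max_a|\Theta_a(\theta,\mathbf t)|.$$
By (13), these series converge geometrically in both directions, uniformly in $N$ and $j$. They are uniformly $\alpha/3$-Hölder in $\mathbf t$, and the functions $\Xi$ form an equicontinuous family. At $\theta(x)=(b^{k_j+i}x)_i$, the number $\Theta_a$ is the second divided difference of $t\mapsto\psi_{u^{(a)}}(x+b^{-k_j}t)$.

First let the $\theta_i$ be independent and uniform. Fix $\mathbf t$, and condition on all coordinates other than $i_1,\dots,i_d$. Then $\Theta_a$ is a constant plus a sinusoid in $\theta_{i_a}$ of amplitude at least $c$. Hence
$$\mathbb P\big(\max_a|\Theta_a|\le2\delta\big)\le C\delta^{d/2}.$$
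A union bound over a net in $\mathcal T$ with $O(\delta^{-9/\alpha})$ points gives $\mathbb P(\Xi\le\delta)\le C_L\delta$. Fix $\delta$ so that this is at most $\varepsilon/2$.

Now let $x$ be uniform in an interval of length $2^{-N+D(N-j)}$. Then $b^{k_j}x$ ranges over an interval whose length tends to infinity. The powers of $b$ are rationally independent. By Weyl's criterion, $\theta(x)$ equidistributes, uniformly in the position of the interval. By equicontinuity, for large $N$ we have $\Xi(\theta(x))>\delta/2$ outside a proportion $\varepsilon$ of the interval.

Take such an $x$, and let $|y-x|<2^{-j-L}$. If $U_j(y)$ contained three points with mutual distances at least $2^{-j-L}$, then (14) would give $\Xi(\theta(x))\le C_L\eta$. This is impossible for small $\eta$. So four intervals of length $2^{-j-L}$ cover $U_j(y)$, and (H2) holds.

### 5.6. Case 4: $b$ is algebraic and $|P_0|=1$

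Now $P$ is the minimal polynomial of $b$ and does not depend on $N$. The product of its roots has modulus at most $1$, and $b>1$ is a root. Fix a root $z=|z|e^{\mathrm i\vartheta}$ with $0<|z|<1$. The set
$$\mathcal S=\{i\in\mathbb Z:|\cos i\vartheta|\ge\tfrac12\}$$
has bounded gaps.

We prove Theorem 2 under a weaker assumption. We require $|c_i|\le K$ for all $i$, but $|c_i|\ge1/K$ only for those $i\ge0$ with $i+i_0\in\mathcal S$. Here $i_0$ is any integer, and the constants will not depend on it. We use induction on the least integer $d\ge1$ with $\lambda b|z|^d\le1$.

If $d=1$, then $|z|\le\gamma$. Case 2 applies, with a source index chosen in $\mathcal S-i_0$.

Let $d\ge2$. Then $|z|>\gamma_*$ for large $N$. In §5.4 use the single sequence
$$u_i=|z|^i\cos\big((k_j+i+i_0)\vartheta\big).$$
The function $t\mapsto\psi_u(b^{-k_j}t)$ satisfies the weaker assumption, with uniform constants and with $\lambda$ replaced by $\lambda|z|\in(1/b,\lambda)$. Its terms with $i<0$ form a uniformly Lipschitz drift, because $\lambda b|z|>1$. Its Hölder exponent is $\beta=-\log_b(\lambda|z|)\in(\alpha,1)$.

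By the induction hypothesis, this function satisfies (3), with uniform constants, on all intervals of length $7$. So there is $M=M(\varepsilon)$, independent of $L$, such that
$$|\{x':|x'-x|\le3\cdot2^{-j},\ |\psi_u(x')-\psi_u(x)|\le r\}|\le Mr2^{-j}\qquad\text{for all }r>0\tag{15}$$
holds for $x$ outside a proportion $\varepsilon/2$ of each interval of length $b^{-k_j}$.

Take $\eta=2^{-\beta L}$. Let $x$ satisfy (15), and let $|y-x|<2^{-j-L}$. By (14) and Hölder continuity, the $2^{-j-L}$-neighbourhood of $U_j(y)$ lies in the set in (15) with $r=C2^{-\beta L}$. Thus $U_j(y)$ is covered by $CM2^{(1-\beta)L}$ intervals of length $2^{-j-L}$.

For large $L$ this number is at most $2^{sL}$, where $s=1-(\alpha+\beta)/2<1-\alpha$. Hence (H2) holds, and Proposition 3 completes the induction.

Cases 1–3 cover transcendental $b$, and Cases 1 and 4 cover algebraic $b$. This proves Theorem 2, and with it Theorem 1. ∎

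## References

1. R. Anttila, B. Bárány, A. Käenmäki, *Level sets of prevalent Hölder functions*, Proc. Amer. Math. Soc. (2025).
2. R. Balka, *Dimensions of graphs of prevalent continuous maps*, arXiv:1503.00865.
3. K. Barański, B. Bárány, J. Romanowska, *On the dimension of the graph of the classical Weierstrass function*, Adv. Math. 265 (2014).
4. B. Bárány, M. Hochman, A. Rapaport, *Hausdorff dimension of planar self-affine sets and measures*, Invent. Math. 216 (2019).
5. Z. Buczolich, *Irregular 1-sets on the graphs of continuous functions*, Acta Math. Hungar. 121 (2008).
6. Z. Buczolich, A. Käenmäki, B. Maga, *Level sets of prevalent Weierstrass functions*, arXiv:2507.15591.
7. S. Dyatlov, L. Jin, *Dolgopyat's method and the fractal uncertainty principle*, Anal. PDE 11 (2018).
8. D. Geman, J. Horowitz, *Occupation densities*, Ann. Probab. 8 (1980).
9. B. R. Hunt, *The Hausdorff dimension of graphs of Weierstrass functions*, Proc. Amer. Math. Soc. 126 (1998).
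10. P. Imkeller, O. Menoukeu Pamen, F. Proske, *Takagi type functions and dynamical systems: the smoothness of the SBR measure and the existence and smoothness of local time*, arXiv:2107.07185.
11. X. Jin, T. Sahlsten, *Absolute continuity of projections and dimension conservation for self-similar sets and measures*, arXiv:2609.29301.
12. J. Li, W. Pan, Y. Tong, D. Xu, *Dimensions of surface repellers and attractors of non-linear planar IFSs*, arXiv:2608.30744.
13. P. Liu, *Hausdorff dimension of graphs of Weierstrass-type functions*, arXiv:2612.15169.
14. H. Ren, W. Shen, *A dichotomy for the Weierstrass-type functions*, Invent. Math. 226 (2021).
15. W. Shen, *Hausdorff dimension of the graphs of the classical Weierstrass functions*, Math. Z. 289 (2018).
16. M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, arXiv:2503.21923.
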